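\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newtheorem{defi}{Definition}[section]
\newtheorem{lem}[defi]{Lemma}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{pro}[defi]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\ty}{\mathsf{s}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip$\diamond$ {\em #1}}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\divop}{div}

\title{L\'evy--Khintchine limits of non-exchangeable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

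\begin{document}

\begin{abstract}
This paper classifies the large population limits of multi-agent systems on networks with independent weights. We only ask that the total input and output of each agent be bounded in probability, and that each weight be small in probability. No structure, density or moment condition is imposed on the network. In the presence of noise, and for any bounded measurable kernel, every limit is a McKean--Vlasov equation in an infinitely divisible random field whose L\'evy--Khintchine triplet consists of extended graphons, and every such equation occurs. The Vlasov equation of Jabin, Poyato and Soler is the case of a pure drift. The Gaussian and jump parts give dynamical mean-field theory on graphs of arbitrarily slowly diverging degree, on diluted networks and on heavy-tailed networks. The noise can be removed for regular kernels and bounded weights.
\end{abstract}

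\maketitle
\tableofcontents

\section{Introduction. Multi-agent systems on random graphs}

We determine in this article the possible macroscopic behaviors of $N$ agents that interact through a network with independent connections. The state $X_i(t)\in\R^d$ of the $i$-th agent solves
\begin{equation}\label{system}
dX_i=b(X_i)\,dt+\sum_{j=1}^N w_{ij}\,K(X_i,X_j)\,dt+\sigma\,dB_i,\qquad X_i(0)=X_i^0,
\end{equation}
where $b$ is Lipschitz, the $B_i$ are Brownian motions and $w_{ii}=0$. The weights $w_{ij}=w_{ij}^N$, the initial data and the Brownian motions are all independent. Each weight has its own law, possibly a Dirac mass. The laws $f_i^0$ of the $X_i^0$ belong to a fixed tight family.

For deterministic weights, Jabin, Poyato and Soler \cite{JPS} showed that two conditions suffice for a mean-field limit: the absolute row and column sums are bounded, and the largest weight tends to zero. We keep these two conditions but only require them {\em in probability}, namely
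\begin{equation}\label{H1}
\lim_{R\to\infty}\ \sup_{N,\,i}\ \sup_{u\in[-1,1]^N}\PP\Big(\Big|\sum_j w_{ij}u_j\Big|+\Big|\sum_j w_{ji}u_j\Big|>R\Big)=0,
\end{equation}
\begin{equation}\label{H2}
\lim_{N\to\infty}\ \max_{i,j}\PP(|w_{ij}|>\eps)=0\quad\mbox{for all }\eps>0.
\end{equation}
This enlarges the class of networks considerably. Weights of size $N^{-1/2}$ and random sign are allowed, although their absolute row sums diverge. So are a few connections of order one per agent, and weights with infinite mean.

The limit is then no longer a Vlasov equation. An agent with label $\xi\in[0,1]$ moves in a random field,
\begin{equation}\label{limit}
dX^\xi=b(X^\xi)\,dt+\Phi^\xi(t,X^\xi)\,dt+\sigma\,dB,\qquad \Phi^\xi(t,x)=L^\xi\big(y\mapsto K(x,y_t)\big).
\end{equation}
Here $L^\xi$ is a random linear functional that acts on functions $k$ of a path $y$. It is independent of $B$ and of $X^\xi(0)\sim f_\xi^0$. Its law is determined by the path laws $f_\zeta=\Law(X^\zeta)$ through
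\begin{equation}\label{LK}
\log\E\, e^{\ii L^\xi(k)}=\ii\int m(\xi,d\zeta)\int k\,df_\zeta+\int n(\xi,d\zeta,da)\int\frac{e^{\ii ak}-1-\ii\tau(a)k}{\tau(a)^2}\,df_\zeta,
\end{equation}
where $\tau(a)=\max(-1,\min(a,1))$ and the last integrand equals $-k^2/2$ at $a=0$. We call the pair $\kappa=(m,n)$ a {\em L\'evy graphon}, see Definition~\ref{levygraphon}. The kernel $m$ is the mean field, the atom of $n$ at $a=0$ produces a Gaussian field, and the rest of $n$ describes the connections that remain visible individually. When $n=0$, the time marginals of $f_\xi$ solve
\begin{equation}\label{vlasov}
\partial_t f+\divop_x\Big(f\,\Big[b(x)+\int_0^1 m(\xi,d\zeta)\int K(x,y)\,f(t,dy,\zeta)\Big]\Big)=\frac{\sigma^2}{2}\Delta_xf,
\end{equation}
which is the equation of \cite{JPS}.

\subsection{Limits for identically distributed weights}
Even for i.i.d.\ weights, the regimes covered by \eqref{H1}--\eqref{H2} have been studied with unrelated methods. Weights of order $1/N$ lead to the classical propagation of chaos \cite{Sz}.

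Centered weights of order $N^{-1/2}$ lead to the Gaussian dynamical mean-field theory of neural networks \cite{SCS}. It was made rigorous for asymmetric Gaussian couplings by Ben Arous and Guionnet \cite{BG}. Other distributions, spatial structure and state-dependent interactions were considered in \cite{CT,DG,DLZ,MS}. These works concern dense networks, with variances of order $1/N$ and light tails.

When each agent has a bounded number of neighbors, the limit follows from local weak convergence \cite{LRW,ORS}. That approach needs a locally finite limiting graph.

Weights in the domain of attraction of a stable law belong to neither class. The operator norm of the matrix diverges, and infinitely many scales of weights contribute to the limit. Such networks were introduced to account for the broad distribution of synaptic strengths \cite{KOT,WG}. Label-free versions of \eqref{limit}--\eqref{LK} were derived by physicists in \cite{AM,KOT,Me,WG}, and we know of no rigorous derivation in the heavy-tailed case. For the linear question of the spectrum, a L\'evy--Khintchine classification of Wigner matrices is due to Jung \cite{Ju}.

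\subsection{The use of graphons for heterogeneous networks}
Graph limits describe networks whose agents play different roles. The extended graphons of \cite{JPS} do so without any structural assumption, and they have since been adapted to spiking neurons \cite{JZ} and to adaptive weights \cite{Ry}. See also \cite{LYZ,Zh} for quantitative estimates and \cite{FZ} for noisy weights. In all these results, the input of an agent obeys a law of large numbers. This allows one to couple the system with independent copies, or to compare it with a product measure in relative entropy.

Under \eqref{H1}--\eqref{H2} the input stays random, and it is correlated with the trajectories through the weights. Stability estimates based on the operator norm are not available either. They already fail for Gaussian weights on graphs of degree much smaller than $\log N$. Results on the related message passing iterations with sparse variance profiles, such as \cite{Ha}, assume at least logarithmic degrees.

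\subsection{Our new result}
Let $\mu_N=\frac1N\sum_i\delta_{X_i}$ be the empirical measure on $\cC=C([0,T],\R^d)$.

\begin{theo}\label{main}
Consider $\sigma>0$, a Lipschitz drift $b$ and a bounded Borel kernel $K$.
\begin{enumerate}[label=(\roman*)]
\item For every L\'evy graphon $\kappa$ and every tight measurable family $(f_\xi^0)$, problem \eqref{limit}--\eqref{LK} has a unique solution $(f_\xi)$.
\item Assume \eqref{H1}--\eqref{H2}. There exist a subsequence, a L\'evy graphon $\kappa$ and a family $(f_\xi^0)$, which do not depend on $b$, $K$, $\sigma$ or $T$, such that along this subsequence
\[
\mu_N\longrightarrow\int_0^1f_\xi\,d\xi\qquad\mbox{weakly on }\cC,\mbox{ in probability.}
\]
\item Every pair $(\kappa,f^0)$ as in (i) is the limit, in the sense of (ii), of some sequence of systems satisfying \eqref{H1}--\eqref{H2}.
\end{enumerate}
\end{theo}

Since the limit is deterministic, the convergence holds for most realizations of the network. The subsequence is only needed to make the network converge: Proposition~\ref{independence} compares the whole sequence, agent by agent, with a system of independent processes. The theorem also gives the exact range of validity of the Vlasov description.

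\begin{cor}\label{iff}
The limit in Theorem~\ref{main}(ii) can be represented, for all $b$ and $K$, by \eqref{limit}--\eqref{LK} with $n=0$ if and only if $\frac1N\sum_{i,j}\E\min(1,w_{ij}^2)\to0$ along the subsequence.
\end{cor}

For the deterministic dynamics, we consider kernels of the form
\begin{equation}\label{regular}
K(x,y)=\int\alpha_\gamma(x)\,\varphi_\gamma(y)\,\nu(d\gamma),\qquad\int\lambda_\gamma\,\nu(d\gamma)<\infty,
\end{equation}
where $\nu\geq0$, and $\alpha_\gamma:\R^d\to\R^d$ and $\varphi_\gamma:\R^d\to\R$ are bounded by $1$ and $\lambda_\gamma$-Lipschitz, with $\lambda_\gamma\geq1$. This includes the Kuramoto and Hopfield interactions, and any $K(x-y)$ with $(1+|k|)\hat K\in L^1$.

\begin{theo}\label{nonoise}
Let $\sigma=0$ and let $K$ satisfy \eqref{regular}. Assume \eqref{H1}--\eqref{H2}, and that $\frac1N\sum_{i,j}\PP(|w_{ij}|>R_0)\to0$ for some $R_0\geq1$. There exist a subsequence, a L\'evy graphon with $n$ supported in $\{|a|\leq R_0\}$ and initial laws $(f^0_\xi)$ such that \eqref{limit}--\eqref{LK} has a unique solution and
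\[
\sup_{t\leq T}d_{BL}\Big(\frac1N\sum_i\delta_{X_i(t)},\int_0^1f_\xi(t)\,d\xi\Big)\to0\quad\mbox{in probability,}
\]
where $d_{BL}$ is the bounded Lipschitz distance.
\end{theo}

Three questions are not settled here. We do not treat unbounded kernels. We do not allow $w_{ij}$ and $w_{ji}$ to be correlated, which is expected to add a reaction term to \eqref{limit}. Finally, our treatment of heavy tails needs $\sigma>0$.

\section{Notations, basic definitions, examples and sketch of the proof}

\subsection{Notations}
We write $\langle g,f\rangle=\int g\,df$. For a signed measure $f$ on $\cC$, $\|f\|_t$ is the supremum of $\langle g,f\rangle$ over Borel functions $|g|\leq1$ of the path up to time $t$, and $\|f\|=\|f\|_T$. For $v\in\R^N$, we use the normalized norms $|v|_p=(\frac1N\sum_i|v_i|^p)^{1/p}$.

The letter $\omega$ denotes a continuous, concave, non-decreasing function with $\omega(0)=0$. Like the constant $C$, it may change from line to line, and it never depends on $N$ or on the agent.

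\subsection{Characteristics and L\'evy graphons}
Fix $\Lambda\geq1$ and a sequence $\eta(R)\to0$ indexed by the integers $R\geq1$. For a Polish space $E$, let $\cM(E)$ be the set of pairs $\mu=(m,n)$, with $m$ a signed measure on $E$ and $n$ a non-negative measure on $E\times\R$, such that
\[
|\mu|:=|m|+n(\cdot\times\R)\ \mbox{ has mass at most }\Lambda,\qquad n(E\times\{|a|>R\})\leq\eta(R)\ \mbox{ for all }R.
\]
We call such pairs {\em characteristics}. If $E$ is compact, then $\cM(E)$ is compact and metrizable for the weak topology. This topology is generated by the functionals $\int g\,dm$ and $\int g\otimes h\,dn$, with $g$ and $h$ continuous and bounded by $1$.

Push-forwards act on the variable in $E$. If $\kappa=(m,n)\in\cM(E)$ and $(f_\zeta)_{\zeta\in E}$ is a measurable family of laws on $\cC$, we set
\[
\kappa f=\Big(\int m(d\zeta)f_\zeta(dy),\ \int n(d\zeta,da)f_\zeta(dy)\Big)\in\cM(\cC).
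\]
To each weight we attach $\kappa_{ij}=(m_{ij},n_{ij})$ and $q_{ij}$, defined by
\[
m_{ij}=\E\,\tau(w_{ij}),\qquad n_{ij}(da)=\tau(a)^2\,\PP(w_{ij}\in da),\qquad q_{ij}=|m_{ij}|+n_{ij}(\R).
\]
The following form of the three-series criterion is proved in the appendix.

\begin{lem}\label{series}
Under \eqref{H1}--\eqref{H2}, we have $\max_{i,j}q_{ij}\to0$. Moreover, there exist $\Lambda$ and $\eta$ such that the row and column sums of $(q_{ij})$ are at most $\Lambda$, and those of $(\PP(|w_{ij}|>R))$ are at most $\eta(R)$.
\end{lem}

In particular, $\kappa_i:=\sum_j\kappa_{ij}\delta_j$ belongs to $\cM(\{1,\dots,N\})$. The continuous counterpart is as follows.

\begin{defi}\label{levygraphon}
A L\'evy graphon is a pair $\kappa=(m,n)\in\cM([0,1]^2)$, for some $\Lambda$ and $\eta$, such that both marginals of $|\kappa|$ have densities bounded by $\Lambda$, and both marginals of $n(\cdot\times\{|a|>R\})$ have densities bounded by $\eta(R)$. We write $\kappa_\xi=(m(\xi,\cdot),n(\xi,\cdot))\in\cM([0,1])$ for its disintegration with respect to $d\xi$.
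\end{defi}

Thus $m$ and the measures $n(\cdot\times A)$ are extended graphons in the sense of \cite{JPS}. By the bound on the second marginal, changing $f$ on a null set of labels changes $\kappa_\xi f$ only for a null set of $\xi$.

\subsection{The random field}
Let $\mu=(m,n)\in\cM(\cC)$. Let $G$ be an isonormal process on $L^2(n(\cdot\times\{0\}))$, and let $\Pi$ be an independent Poisson measure with intensity $\tau(a)^{-2}n$ on $\{a\neq0\}$. With $\widetilde\Pi$ the compensated measure, we define for bounded Borel $k$
\begin{equation}\label{Lmu}
L_\mu(k)=\int k\,dm+G(k)+\int\tau(a)k(y)\,d\widetilde\Pi+\int(a-\tau(a))k(y)\,d\Pi.
\end{equation}
Formula \eqref{LK} says that $L^\xi$ has the law of $L_{\kappa_\xi f}$.

The functional $L_\mu$ is continuous in probability on the separable space $L^2(|\mu|)$. Hence $\Phi(t,x)=L_\mu(y\mapsto K(x,y_t))$ has a jointly measurable version. The equation in \eqref{limit} is understood in the weak sense, with $L^\xi$ measurable at time $0$ and $\int_0^T|\Phi^\xi(t,X^\xi_t)|^2dt<\infty$ almost surely. It is required to hold for a.e.\ $\xi$.

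\subsection{Examples of convergence}
For deterministic weights, $\sum_jw_{ij}^2\to0$. Hence $n=0$ and the limit is \eqref{vlasov}.

Next, take {\em any} directed graph whose in-degrees and out-degrees all equal $D=D_N\to\infty$, at any speed. Put i.i.d.\ weights on its edges and take i.i.d.\ initial data. In the three cases below, the types defined in Section~\ref{sec:graphons} all converge to a single point. The whole sequence then converges, to a law $f$ without labels.
\begin{itemize}
\item If $w_{ij}=\pm D^{-1/2}$ with fair signs, then $\Phi$ is the centered Gaussian field with covariance $\int K(x,y_t)\otimes K(x',y_{t'})\,f(dy)$. The equations of \cite{SCS} therefore hold on all these graphs.
\item If $w_{ij}$ is Bernoulli with mean $c/D$, then $\Phi(t,x)=\sum_l K(x,Y^l_t)$, with a Poisson number of mean $c$ of independent paths $Y^l\sim f$.
\item If $w_{ij}=D^{-1/\alpha}S_{ij}$, with $S_{ij}$ standard symmetric $\alpha$-stable and $0<\alpha<2$, then $\E e^{\ii L(k)}=\exp(-\int|k|^\alpha df)$.
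\end{itemize}
In general all these behaviors coexist, in proportions that depend on the agent.

\subsection{Sketch of the proof}\

\step{Step 1: One agent in a random field.} Section~\ref{sec:mckean} studies the map $\Psi$ that sends characteristics to the law of the corresponding agent. After averaging over the field, $\Psi$ is a contraction in total variation, with no moment condition on the weights. Girsanov's theorem was used to obtain such contractions for deterministic fields in \cite{La}.

\step{Step 2: Propagation of independence.} As in \cite{BG}, averaging the Girsanov density over the rows of $w$ gives a product $\prod_iZ_i(X)$. We show in Section~\ref{sec:independence} that, for most $i$, the factor $Z_i$ sees the other agents only through finitely many local averages. These take $e^{o(N)}$ essentially different values, a low complexity property in the spirit of \cite{BM,CD}. We have no estimate at all on the remaining factors. The key point is that none is needed, because any subfamily of the factors integrates to one.

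\step{Step 3: Identifying the limit.} In Section~\ref{sec:graphons}, each agent is labeled by its iterated characteristics. This adapts the iterated degree measures of \cite{GR}, and takes the place of the hierarchy of observables of \cite{JPS}.

\step{Step 4: Removing the noise.} Section~\ref{sec:nonoise} replaces the missing bound on the operator norm by a log-Lipschitz bound on bounded vectors, valid at every sparsity.

\section{A McKean SDE in a random field}\label{sec:mckean}

In Sections~\ref{sec:mckean}--\ref{sec:proof} we have $\sigma>0$, and we rescale space so that $\sigma=1$. We set $M=\|K\|_{\infty}$ and fix a compact convex set $\cP_0$ of laws that contains all the initial laws. Let $\sW_{f^0}$ be the law of the solution to $dx=b(x)\,dt+dB$ with $x_0\sim f^0$, and let $\sW_i=\sW_{f_i^0}$. On $\cC$, we regard $B_t=x_t-x_0-\int_0^tb(x_s)\,ds$ as a continuous function of the path.

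\subsection{Uniform absolute continuity}
We call {\em input} a random functional $L$ of one of two kinds. The first is $L_\mu$, for $\mu\in\cM(\cC)$. The second is a row of the network acting on fixed paths $y\in\cC^N$,
\[
L_i^y(k)=\sum_jw_{ij}\,k(y_j),\qquad\mbox{with characteristics}\quad\mu_i^y=\sum_j\kappa_{ij}\delta_{y_j}\in\cM(\cC).
\]

\begin{lem}\label{inputs}
Let $L$ be an input with characteristics $\mu$. There is a random variable $\Theta$ such that, for all $R\geq1$ and all Borel $k:\cC\to\R^d$ with $|k|\leq2M$,
\begin{equation}\label{subgauss}
\PP(\Theta>R)\leq\omega(1/R),\qquad\E\big[e^{|L(k)|^2/A_R}\,\I_{\Theta\leq R}\big]\leq A_R,
\end{equation}
\begin{equation}\label{small}
\E\min(1,|L(k)|)\leq\omega\Big(\int|k|\,d|\mu|\Big).
\end{equation}
The constants $A_R$ and the function $\omega$ do not depend on the input.
\end{lem}

\begin{proof}
By atoms $(a,y)$ we mean the points of $\Pi$ in the first case, and the pairs $(w_{ij},y_j)$ in the second. In both cases
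\[
L(k)=\int k\,dm+S(k)+\sum_{\rm atoms}(a-\tau(a))k(y),
\]
with $S(k)$ centered and $\E|S(k)|^2\leq\int|k|^2dn$. Set $\Theta=\sum_{\rm atoms}a^2$.

With probability at least $1-\eta(r)$, no atom has $|a|>r$. The atoms with $|a|\leq r$ satisfy $\E\sum a^2\leq r^2\Lambda$ and $\E\sum|a-\tau(a)||k(y)|\leq r\int|k|\,dn$. This proves \eqref{small} and the first half of \eqref{subgauss}.

For the second half, we may take $k$ scalar. We use the inequality $e^{z-z^2/2}\leq1+z+z^2/2$, familiar from self-normalized sums \cite{De}. Apply it to each term of $S(k)$ for a row, and inside the exponential formula for $\Pi$ in the case of $L_\mu$. It gives
\[
\E\exp\big(sS(k)-Cs^2(1+\Theta)\big)\leq1,\qquad s\in\R.
\]
Hence $S(k)$ is sub-Gaussian on $\{\Theta\leq R\}$. On this event, the two other terms of $L(k)$ add up to at most $2M(\Lambda+R)$, because $|a-\tau(a)|\leq a^2$.
\end{proof}

\begin{lem}\label{girsanov}
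On a filtered space with probability $\Q$, let $B$ be a Brownian motion of any finite dimension and $\beta$ a progressive process. Assume that \eqref{subgauss} holds for all $t$, with $\beta_t$ in place of $L(k)$ and an $\cF_0$-measurable $\Theta$. Then $\rho=\exp(\int_0^T\beta\cdot dB-\frac12\int_0^T|\beta|^2dt)$ satisfies, for all events $E$ and all $\delta>0$,
\[
\E_\Q[\rho\,|\,\cF_0]=1,\qquad\E_\Q[\rho\,\I_E]\leq\omega(\Q(E)),\qquad\Q(\rho\leq\delta)\leq\omega(\delta).
\]
\end{lem}

\begin{proof}
Replace $\beta$ by $\beta\,\I_{\Theta\leq R}$, stop it when $\int|\beta|^2$ reaches a level $l$, and let $\Q'$ be the tilted probability. Its relative entropy with respect to $\Q$ on $\cF_t$ is $H(t)=\frac12\E_{\Q'}\int_0^t|\beta|^2$. The entropy inequality gives
\[
\E_{\Q'}|\beta_t|^2\leq A_R\big(H(t)+\log(1+A_R)\big).
\]
By Gronwall's lemma, $H(T)\leq C_R$ uniformly in $l$. The stopped densities are thus uniformly integrable, and letting $l\to\infty$ yields
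\[
\E_\Q[\rho\,\I_{\Theta\leq R}]=\Q(\Theta\leq R),\qquad\E_\Q[\rho\log\rho\ \I_{\Theta\leq R}]\leq C_R.
\]
It follows that $\E_\Q\rho=1$, so the exponential is a martingale and $\E_\Q[\rho\,\I_{\Theta>R}]\leq\omega(1/R)$. This proves the first two claims. The third holds because $\int|\beta|^2$, and hence $\log\rho$, is bounded in probability.
\end{proof}

Given an input $L$ and an independent path $x\sim\sW_{f^0}$, let $\rho(L,x)$ be this density for $\beta_t=L(y\mapsto K(x_t,y_t))$. We define
\[
\Psi(f^0,\mu)(dx)=\E[\rho(L_\mu,x)]\ \sW_{f^0}(dx).
\]
By Girsanov's theorem, this is the law of a weak solution to $dX=(b+\Phi)\,dt+dB$. Solutions with $\int|\Phi(t,X_t)|^2dt<\infty$ are unique in law, by \cite[Proposition 5.3.10]{KS} applied conditionally on $L_\mu$. Problem \eqref{limit}--\eqref{LK} and its discrete analogue therefore read
\begin{equation}\label{fixed}
f_\xi=\Psi(f_\xi^0,\kappa_\xi f)\ \mbox{ for a.e. }\xi,\qquad\qquad f_i=\Psi(f_i^0,\kappa_if)\ \mbox{ for }1\leq i\leq N.
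\end{equation}

The same estimate controls the effect of disconnecting one agent. Let $\PP$ be the joint law of $(w,X)$ in \eqref{system}. Let $\Q_i$ be their joint law when $X$ solves the system in which row $i$ and column $i$ are replaced by zero. Under $\Q_i$, the row $i$ of $w$, the path $X_i\sim\sW_i$ and the family of the other paths are independent.

\begin{lem}\label{cavity}
For every event $E$, $\PP(E)\leq\omega(\Q_i(E))$.
\end{lem}

\begin{proof}
The density $d\PP/d\Q_i$ is the exponential associated with the drift whose components are $\sum_jw_{ij}K(X_i,X_j)$ and $w_{ji}K(X_j,X_i)$, $j\neq i$. Apply Lemma~\ref{inputs} conditionally on $X$, and then Lemma~\ref{girsanov} with $\Theta=\sum_j(w_{ij}^2+w_{ji}^2)$.
\end{proof}

We fix a function $\omega_0(r)\geq r$ that is valid both in Lemma~\ref{cavity} and in Lemma~\ref{girsanov} for all inputs and all kernels bounded by $M$. Let $\cP$ be the set of laws $f$ on $\cC$ with initial law $f^0\in\cP_0$ and $f(E)\leq\omega_0(\sW_{f^0}(E))$ for all $E$. This set is tight. It contains every $\Psi(f^0,\mu)$ and the law of every $X_j$ under $\PP$. It also contains the law of $X_j$ under $\Q_i$, because setting weights to zero preserves the bounds of Lemma~\ref{series}.

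\subsection{Approximation by simple kernels}
Given a step $h$ that divides $T$, let $[t]=h\lfloor t/h\rfloor$. A {\em simple kernel} is a finite sum
\[
K'_t(x,y)=\sum_r\alpha_r(x_{[t]})\,\varphi_r(y_{[t]}),\qquad|K'|\leq M,
\]
with $\alpha_r$, $\varphi_r$ continuous and bounded, and $|\varphi_r|\leq1$. It depends on $y$ only through the finite vector $\varphi(y)=(\varphi_r(y_{lh}))_{r,l}$, which lies in a cube $Q$. We denote by $\rho'$ and $\Psi'$ the objects obtained by using $K'$ in place of $K$.

\begin{lem}\label{approx}
For a simple kernel and $f^0\in\cP_0$, set
\[
\Delta(y)=\int\!\!\int_0^T|K(x_t,y_t)-K'_t(x,y)|\,dt\,\sW_{f^0}(dx).
\]
\begin{enumerate}[label=(\roman*)]
\item For every $\eps>0$ there is a simple kernel such that $\langle\Delta,f\rangle\leq\eps$ for all $f^0\in\cP_0$ and $f\in\cP$.
\item For every input, $\E|\rho-\rho'|\leq\omega(\int\Delta\,d|\mu|)$, with $\omega$ independent of $K'$. In particular, the same bound holds for $\|\Psi(f^0,\mu)-\Psi'(f^0,\mu)\|$.
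\end{enumerate}
\end{lem}

\begin{proof}
(i) The measures $\sW_{f^0}\otimes f$ form a tight family. For $t\geq t_0>0$, the corresponding laws of $(x_t,y_t)$ give uniformly small mass to sets of small Lebesgue measure. This is clear for Brownian paths. It extends to $\sW_{f^0}$ by Girsanov's theorem and localization, and then to $f\in\cP$ by definition.

By Lusin's theorem, we may thus replace $K$ by a continuous, compactly supported kernel bounded by $M$. A partition of unity in $y$ makes it of finite rank, up to a small uniform error. Tightness finally allows us to replace $t$ by $[t]$.

(ii) Let $\beta,\beta'$ be the two drifts. By \eqref{small} and Jensen's inequality, $\E\int\min(1,|\beta-\beta'|)\,dt\leq\omega(\int\Delta\,d|\mu|)$. By \eqref{subgauss}, both drifts have bounded fourth moments on $\{\Theta\leq R\}$. Hence $\int|\beta-\beta'|^2dt$ and $\log(\rho/\rho')$ tend to zero in probability with $\int\Delta\,d|\mu|$, uniformly in the data. The uniform integrability in Lemma~\ref{girsanov} concludes the proof.
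\end{proof}

\begin{lem}\label{continuity}
Fix a simple kernel. There is a continuous function $z>0$ on $\cC\times\cM(Q)$ such that $\E\rho'(L_\mu,x)=z(x,\varphi_\#\mu)$. Moreover,
\begin{equation}\label{accompany}
\frac{\E\rho'(L_i^y,x)}{z(x,\varphi_\#\mu_i^y)}\to1\quad\mbox{as }N\to\infty,
\end{equation}
uniformly in $i$, $y$, and $x$ in compact sets. As a function of $(f^0,\varphi_\#\mu)$, the law $\Psi'(f^0,\mu)$ is weakly continuous. It is also uniformly continuous in total variation with respect to $\varphi_\#\mu$, uniformly in $f^0\in\cP_0$.
\end{lem}

\begin{proof}
We have $\rho'=r(\ell,x)$, where $\ell=L(\varphi)$ is a finite vector. The function $r$ is continuous and positive, and it is bounded by $\exp(\sum_l|B_{(l+1)h}-B_{lh}|^2/2h)$. Hence $\E\rho'$ is jointly continuous in $x$ and in the law of $\ell$. For $L=L_\mu$, this law depends continuously on $\varphi_\#\mu$, by \eqref{LK} and L\'evy's continuity theorem.

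For a row, $\E e^{\ii s\cdot\ell}=\prod_j(1+c_j)$, where $c_j=\E e^{\ii w_{ij}s\cdot\varphi(y_j)}-1$ satisfies $|c_j|\leq C_sq_{ij}$. For $L_{\mu_i^y}$, the same characteristic function equals $\exp(\sum_jc_j)$. The two differ by $O(\max q_{ij})$. Arguing along convergent subsequences in the compact set $\cM(Q)$ gives \eqref{accompany}.

The statements on $\Psi'$ follow from the uniform continuity of $z$ on compact sets, the tightness of $\cP$, the uniform integrability of the densities, and the weak continuity of $f^0\mapsto\sW_{f^0}$.
\end{proof}

\subsection{Stability without moments}

\begin{pro}\label{contraction}
There exist a distance $\sd$ equivalent to $\|\cdot\|$, and constants $C_0,R_1$ with $C_0\eta(R_1)\leq1/4$, with the following property. Let $\kappa=(m,n)\in\cM(E)$, and let $f_\zeta,\tilde f_\zeta\in\cP$ have the same initial law for each $\zeta$. Then
\[
\sd\big(\Psi(f^0,\kappa f),\Psi(f^0,\kappa\tilde f)\big)\leq\int\sd(f_\zeta,\tilde f_\zeta)\,\Big[\frac{|\kappa|(d\zeta)}{4\Lambda}+C_0\,n(d\zeta\times\{|a|>R_1\})\Big].
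\]
\end{pro}

\begin{proof}
By Lemma~\ref{approx}, it is enough to treat simple kernels, with constants that do not depend on the kernel. Fix $s\leq t$ and a function $|g|\leq1$ of the path up to time $t$, and set $\Gamma(\ell)=\int g(x)\,r(\ell,x)\,\sW_{f^0}(dx)$.

\step{Step 1: Derivatives of $\Gamma$.} Moving $\ell$ in a direction $v$ adds a bounded drift $k_v$. Put $[v]^2=\int_0^t\sup_x|k_v(t',x)|^2dt'$. Let $\E_\ell$ refer to the law $r(\ell,\cdot)\sW_{f^0}$, and let $I_v$ be the integral of $k_v$ on $[0,t]$ against the Brownian motion of that law. Then
\[
\Gamma(\ell+v)=\E_\ell\big[g\,\exp(I_v-\tfrac12\langle I_v\rangle)\big].
\]
Differentiating, and using the Burkholder--Davis--Gundy inequality, we find
\begin{equation}\label{derivatives}
|D^p\Gamma(\ell)(v_1,\dots,v_p)|\leq C\,[v_1]\cdots[v_p],\qquad p\leq3,
\end{equation}
{\em uniformly in $\ell$}. If $y^s$ is the path $y$ stopped at time $s$, then $[\varphi(y)]\leq M\sqrt T$ and $[\varphi(y)-\varphi(y^s)]\leq2M\sqrt{t-s}$.

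\step{Step 2: Interpolation.} Let $\ell_u$ and $\tilde\ell_u$ be independent L\'evy processes whose values at $u=1$ have the laws of $L_{\kappa f}(\varphi)$ and $L_{\kappa\tilde f}(\varphi)$. We differentiate $\E\Gamma(\ell)$ at $\ell=\ell_u+\tilde\ell_{1-u}$, using the generators of the two processes \cite[\S31]{Sa}. This gives
\[
\langle g,\Psi'(f^0,\kappa f)-\Psi'(f^0,\kappa\tilde f)\rangle=\int\langle H,f_\zeta-\tilde f_\zeta\rangle\,m(d\zeta)+\int\langle H_a,f_\zeta-\tilde f_\zeta\rangle\,n(d\zeta,da),
\]
where, with $v=\varphi(y)$,
\[
H(y)=\int_0^1\E\,D\Gamma(\ell)v\,du,\qquad H_a(y)=\int_0^1\E\,\frac{\Gamma(\ell+av)-\Gamma(\ell)-\tau(a)D\Gamma(\ell)v}{\tau(a)^2}\,du,
\]
and $H_0$ is defined by continuity. These functions depend on $y$ only up to time $t$. By \eqref{derivatives}, together with Taylor's formula for $|a|\leq1$ and $|\Gamma|\leq1$ for $|a|>1$,
\[
|H_a|\leq C,\qquad|H_a(y)-H_a(y^s)|\leq C(1+|a|)\sqrt{t-s}.
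\]
The function $H$ obeys the same bounds with $a=0$.

For $|a|\leq R$, and likewise for $H$, we split $H_a(y)$ into $H_a(y^s)$ and the remainder. Writing $e_\zeta(t)=\|f_\zeta-\tilde f_\zeta\|_t$, we obtain
\begin{equation}\label{twotimes}
\begin{split}
\|\Psi'(f^0,\kappa f)-\Psi'(f^0,\kappa\tilde f)\|_t\leq{}& CR\int\big(e_\zeta(s)+\sqrt{t-s}\,e_\zeta(t)\big)\,|\kappa|(d\zeta)\\
&+C_0\int_{|a|>R}e_\zeta(t)\,n(d\zeta,da),
\end{split}
\end{equation}
with $C$ and $C_0$ independent of $R$.

\step{Step 3: Choice of the distance.} Choose $R=R_1$ with $C_0\eta(R_1)\leq1/4$. Then choose $\delta=T/l_0$ and $\theta>0$ with $CR_1(\theta+\sqrt\delta)\leq1/(4\Lambda)$, and set
\[
\sd(f,\tilde f)=\sum_{l=1}^{l_0}\theta^l\|f-\tilde f\|_{l\delta}.
\]
Take $s=(l-1)\delta$ and $t=l\delta$ in \eqref{twotimes}, multiply by $\theta^l$ and sum. Since $e_\zeta(0)=0$, the claim follows.
\end{proof}

The measure in brackets has mass at most $1/2$. The contraction principle, in the supremum norm over labels, gives the following result.

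\begin{cor}\label{wellposed}
Each of the two problems in \eqref{fixed} has a unique solution. The $k$-th Picard iterate, started from $\sW_{f_\xi^0}$ or $\sW_i$, is within $C2^{-k}$ of it in total variation, uniformly in the label and in $N$.
\end{cor}

\section{Propagation of independence}\label{sec:independence}

The goal of this section is to compare \eqref{system} with the solution $(f_i)$ of the discrete problem in \eqref{fixed}.

\begin{pro}\label{independence}
Under \eqref{H1}--\eqref{H2}, for any Borel functions $g_i=g_i^N:\cC\to[-1,1]$,
\[
\E\,\Big|\frac1N\sum_{i=1}^N\big(g_i(X_i)-\langle g_i,f_i\rangle\big)\Big|\to0.
\]
In particular, $\frac1N\sum_i\|\Law(X_i)-f_i\|\to0$.
\end{pro}

\subsection{The averaged density}
For fixed $w$, the law of $X$ has density $\prod_i\rho(L_i^X,X_i)$ with respect to $\sW=\bigotimes_i\sW_i$. The $i$-th factor involves only row $i$, and the rows are independent. Hence the law of $X$ has density
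\[
\prod_{i=1}^NZ_i(X),\qquad Z_i(x)=\E_w\,\rho(L_i^x,x_i).
\]
For every set $J$ of indices and almost every $(x_i)_{i\notin J}$,
\begin{equation}\label{causal}
\int\prod_{i\in J}Z_i(x)\,\prod_{i\in J}\sW_i(dx_i)=1.
\end{equation}
Indeed, for fixed $w$, the product of the $\rho(L_i^x,x_i)$ over $i\in J$ is the Girsanov density of the agents of $J$ driven by the prescribed paths of the others, and this drift is bounded.

We call a sequence of deterministic $N\times N$ matrices $c$ {\em diffuse} if its absolute row and column sums are at most $\Lambda$ and $\max|c_{ij}|\to0$. Examples are $c_{ij}=1/N$, $c_{ij}=m_{ij}$, and $c_{ij}=\int h\,dn_{ij}$ with $|h|\leq1$. The next observation is essentially contained in \cite{BM}.

\begin{lem}\label{net}
If $c$ is diffuse and $\eps>0$, then $c[-1,1]^N$ can be partitioned into $e^{o(N)}$ Borel sets of $|\cdot|_1$-diameter at most $\eps$.
\end{lem}

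\begin{proof}
The operator norm of $c$ is at most $\Lambda$, and $\sum c_{ij}^2=o(N)$. Thus only $o(N)$ singular values exceed $\eps/4$. The set lies within $|\cdot|_2$-distance $\eps/4$ of a ball of radius $\Lambda$ in a subspace of dimension $o(N)$. That ball is covered by $(C\Lambda/\eps)^{o(N)}$ balls of radius $\eps/4$.
\end{proof}

We now introduce the random laws
\[
F_i=\Psi(f_i^0,\mu_i^X)\in\cP.
\]
Thus $F_i$ is the law of a new agent exposed, through a new input, to the actual trajectories of the system.

\begin{lem}\label{mixture}
Let $\eps>0$. For $N$ large, there exist a Borel partition of $\cC^N$ into $e^{o(N)}$ cells and, for each cell, probability measures $\hat f_i=\hat z_i\sW_i$, $1\leq i\leq N$, such that for the cell containing $X$
\[
\frac1N\sum_i\PP\big(Z_i(X)>e^\eps\hat z_i(X_i)\big)\leq\eps^2,\qquad\frac1N\sum_i\E\|\hat f_i-F_i\|\leq\eps.
\]
\end{lem}

\begin{proof}
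\step{Step 1: Reduction to a simple kernel.} Take $K'$ from Lemma~\ref{approx}(i) with accuracy $\eps'$, and define $Z_i'$ and $F_i'$ accordingly. We apply Lemma~\ref{approx}(ii) conditionally on the paths $X_j$, $j\neq i$. Their laws belong to $\cP$ under both $\Q_i$ and $\PP$, so Jensen's inequality gives
\[
\E_{\Q_i}|Z_i-Z_i'|\leq\omega(\Lambda\eps'),\qquad\E\|F_i-F_i'\|\leq\omega(\Lambda\eps').
\]
If $Z_i'(x)\leq\delta$, then $\rho'(L_i^x,x_i)\leq2\delta$ with probability at least $1/2$. Lemma~\ref{girsanov} therefore gives $\Q_i(Z_i'\leq\delta)\leq2\omega(2\delta)$.

Consequently, $Z_i/Z_i'\to1$ in $\Q_i$-probability as $\eps'\to0$, uniformly in $i$ and $N$. By Lemma~\ref{cavity}, the same holds in $\PP$-probability. We fix $\eps'$ so that
\[
\PP(Z_i>e^{\eps/2}Z_i')\leq\eps^2/2,\qquad\E\|F_i-F_i'\|\leq\eps/2.
\]

\step{Step 2: The partition.} Let $\delta>0$. Since $\cM(Q)$ is compact, finitely many of the functionals that define its topology determine a point up to distance $\delta$. Evaluated at $(\varphi_\#\mu_i^y)_{i\leq N}$, each of them gives a vector $cu$, with $c$ diffuse and $u_j=g(\varphi(y_j))\in[-1,1]$.

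By Lemma~\ref{net} and Markov's inequality, we can thus partition $\cC^N$ into $e^{o(N)}$ cells with the following property. If $y$ and $\hat y$ lie in the same cell, then $\varphi_\#\mu_i^y$ and $\varphi_\#\mu_i^{\hat y}$ are within distance $\delta$ for all but $\delta N$ indices. Choose one $\hat y$ in each cell, and set $\hat z_i=z(\cdot,\varphi_\#\mu_i^{\hat y})$.

There is a compact subset of $\cC$ that contains each $X_i$ with probability at least $1-\eps^2/4$. Let $\delta$ be small and $N$ large. By Lemma~\ref{continuity}, every non-exceptional index satisfies $\|\hat f_i-F_i'\|\leq\eps/4$, and also $Z_i'(X)\leq e^{\eps/2}\hat z_i(X_i)$ if $X_i$ lies in that compact set. This concludes the proof.
\end{proof}

\subsection{A self-consistent law of large numbers}

\begin{lem}\label{LLN}
If $c$ is diffuse and $g_j:\cC\to[-1,1]$ are Borel functions, then
\[
\E\,\frac1N\sum_i\Big|\sum_jc_{ij}\big(g_j(X_j)-\langle g_j,F_j\rangle\big)\Big|\to0.
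\]
\end{lem}

\begin{proof}
Fix $\eps\in(0,1/2)$ and use Lemma~\ref{mixture}. Set
\[
V_j=g_j(X_j)-\langle g_j,\hat f_j\rangle,\qquad J(X)=\{j:\ Z_j(X)>e^\eps\hat z_j(X_j)\}.
\]
By Markov's inequality, $\PP(|J(X)|>\eps N)\leq\eps$. Lemma~\ref{net}, applied to $c^\top$, gives a deterministic set $\mathcal N\subset[-\Lambda,\Lambda]^N$ of cardinality $e^{o(N)}$ such that
\begin{equation}\label{dual}
|cV|_1=\sup_{u\in[-1,1]^N}\frac1N\,(c^\top u)\cdot V\leq2\eps+\max_{v\in\mathcal N}\frac1N\,v\cdot V.
\end{equation}

Fix a cell, a vector $v\in\mathcal N$ and a set $J$ with $|J|\leq\eps N$. On the event that $X$ lies in this cell and $J(X)=J$, the density of $X$ is at most
\[
e^{\eps N}\prod_{j\notin J}\hat z_j(X_j)\,\prod_{j\in J}Z_j(X).
\]
The sum $\sum_{j\notin J}v_jV_j$ now depends only on the paths outside $J$. We may therefore integrate out the paths in $J$ by \eqref{causal}, which leaves the product measure $\bigotimes_{j\notin J}\hat f_j$. Hoeffding's inequality yields
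\[
\PP\Big(X\in\mbox{cell},\ J(X)=J,\ \sum_{j\notin J}v_jV_j>\delta N\Big)\leq\exp\Big(\eps N-\frac{\delta^2N}{2\Lambda^2}\Big).
\]
There are at most $\exp(N\eps\log(e/\eps)+o(N))$ choices of the cell, $v$ and $J$. For $\delta^2=8\Lambda^2\eps\log(e/\eps)$, the sum of all these probabilities tends to zero.

By \eqref{dual}, we then have $|cV|_1\leq\delta+C\eps$ with probability at least $1-\eps-o(1)$, while $|cV|_1\leq2\Lambda$ always. Replacing $\hat f_j$ by $F_j$ costs at most $\Lambda\eps$ in expectation. We conclude by letting $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{independence}]
Fix a simple kernel. Apply Lemma~\ref{LLN} with $c_{ij}=m_{ij}$ or $c_{ij}=\int h\,dn_{ij}$, and with $g_j=g\circ\varphi$. It shows that the distance in $\cM(Q)$ between $\varphi_\#\mu_i^X$ and $\varphi_\#(\kappa_iF)$ tends to zero, in expectation and on average over $i$. By Lemma~\ref{continuity}, so does $\|\Psi'(f_i^0,\mu_i^X)-\Psi'(f_i^0,\kappa_iF)\|$.

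Since $\Law(X_j)$ and $F_j$ belong to $\cP$, Lemma~\ref{approx} lets us return to the kernel $K$. We obtain
\[
r_N:=\E\,\frac1N\sum_i\sd\big(F_i,\Psi(f_i^0,\kappa_iF)\big)\to0.
\]
We now average Proposition~\ref{contraction} over $i$ and use the column bounds of Lemma~\ref{series}:
\[
\E\,\frac1N\sum_i\sd(F_i,f_i)\leq r_N+\frac12\,\E\,\frac1N\sum_i\sd(F_i,f_i).
\]
The left-hand side therefore tends to zero. The first claim follows from Lemma~\ref{LLN} with $c_{ij}=1/N$. For the second, take $g_i$ to be the sign of $\Law(X_i)-f_i$.
\end{proof}

\section{L\'evy graphons as limits of networks}\label{sec:graphons}

\subsection{The type of an agent}
Define compact metrizable spaces by $\Xi_0=\cP_0$ and $\Xi_{k+1}=\Xi_k\times\cM(\Xi_k)$, and let $\Xi$ be their inverse limit. Given a L\'evy graphon and initial laws, the {\em type} $\ty(\xi)=(\ty^k(\xi))_k\in\Xi$ of a label is defined by
\[
\ty^0(\xi)=f_\xi^0,\qquad\ty^{k+1}(\xi)=\big(\ty^k(\xi),\ \ty^k_\#\kappa_\xi\big).
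\]
The type $\ty_N(i)$ of an agent is defined in the same way from $\kappa_i$ and $f_i^0$. We denote by $\pi_{\kappa,f^0}$ and $\pi_N$ the laws of the type of a uniformly chosen label and of a uniformly chosen agent. These objects do not involve $b$, $K$, $\sigma$ or $T$.

\begin{lem}\label{types}
If $\pi_N\to\pi_{\kappa,f^0}$, then the solutions of \eqref{fixed} satisfy $\frac1N\sum_if_i\to\int_0^1f_\xi\,d\xi$ weakly.
\end{lem}

\begin{proof}
Define $P^k:\Xi_k\to\cP$ by $P^0(f^0)=\sW_{f^0}$ and $P^{k+1}(s,\mu)=\Psi(f^0,\mu P^k)$, where $f^0$ is the first coordinate of $s\in\Xi_k$.

These maps are weakly continuous. Indeed, if $P^k$ is, then so is $\mu\mapsto\varphi_\#(\mu P^k)$. By Lemma~\ref{continuity}, $\Psi'(f^0,\mu P^k)$ is then continuous for each simple kernel. By Lemma~\ref{approx}, $P^{k+1}$ is a uniform limit of such maps.

The $k$-th Picard iterates for \eqref{fixed} are exactly $P^k(\ty^k(\xi))$ and $P^k(\ty_N^k(i))$. The claim follows from Corollary~\ref{wellposed}.
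\end{proof}

\subsection{Compactness and density}

\begin{pro}\label{compactness}
Under \eqref{H1}--\eqref{H2}, there exist a subsequence and a pair $(\kappa,f^0)$ such that $\pi_N\to\pi_{\kappa,f^0}$. Along this subsequence, $\frac1N\sum_{i,j}n_{ij}(\R)$ converges to the total mass of $n$.
\end{pro}

\begin{proof}
Extract a subsequence along which $\pi_N\to\pi$ and
\[
\frac1N\sum_{i,j}\kappa_{ij}\,\delta_{(\ty_N(i),\ty_N(j))}\to\bar\kappa=(\bar m,\bar n)\quad\mbox{in }\cM(\Xi^2).
\]
By Lemma~\ref{series} and lower semicontinuity, both marginals of $|\bar\kappa|$ are at most $\Lambda\pi$, and both marginals of $\bar n(\cdot\times\{|a|>R\})$ are at most $\eta(R)\pi$. We may thus write $\bar\kappa=\pi(ds)\,\bar\kappa_s$.

Let $\mu^k(s)\in\cM(\Xi_k)$ be the corresponding coordinate of $s\in\Xi$. For $\pi$-a.e.\ $s$,
\begin{equation}\label{consistent}
\mbox{the projection of }\bar\kappa_s\mbox{ to }\Xi_k\mbox{ equals }\mu^k(s).
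\end{equation}
To see this, test both sides against a continuous function of $s$ times a bounded continuous function on $\Xi_k$ or $\Xi_k\times\R$. The resulting identity holds for every $N$ by the definition of types, and it passes to the limit.

Choose a Borel map $\chi:[0,1]\to\Xi$ that sends Lebesgue measure to $\pi$, and let $p_s$ be the conditional law of $\xi$ given $\chi(\xi)=s$. Define $\kappa_\xi=\int\bar\kappa_{\chi(\xi)}(ds)\,p_s$, and let $f_\xi^0$ be the first coordinate of $\chi(\xi)$. The bounds on the marginals show that $\kappa$ is a L\'evy graphon. By \eqref{consistent} and induction on $k$, we have $\ty=\chi$ almost everywhere, so that $\pi_{\kappa,f^0}=\pi$. Finally, $n$ and $\bar n$ have the same mass.
\end{proof}

\begin{pro}\label{density}
For every pair $(\kappa,f^0)$ as in Theorem~\ref{main}(i), there is a sequence of systems satisfying \eqref{H1}--\eqref{H2} with $\pi_N\to\pi_{\kappa,f^0}$.
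\end{pro}

\begin{proof}
Let $E_l$ be the averaging operator on the dyadic intervals of length $2^{-l}$. Average $f^0$ over these intervals, and $\kappa$ over the corresponding squares. The operators $A$ defined by $m$ and by $\int h(a)\,n(\cdot,da)$ are bounded on $L^1([0,1])$, and they become $E_lAE_l$. Since $E_l\to\mathrm{Id}$ strongly, induction on $k$ shows that the averaged types $\ty^k$ converge in measure to the original ones.

For fixed $l$, we are left with $2^l$ populations and scalar characteristics $\kappa^{pq}$. Divide $N$ agents into $2^l$ equal blocks with the corresponding initial laws. For $i\neq j$ in blocks $p$ and $q$, give $w_{ij}$ the infinitely divisible law with characteristics $2^l\kappa^{pq}/N$.

Each sum in \eqref{H1} then has the form \eqref{Lmu}, with characteristics controlled by $\Lambda$ and $\eta$. Hence \eqref{H1} holds uniformly in $l$ and $N$ by Lemma~\ref{inputs}. We enlarge $\Lambda$ and $\eta$ according to Lemma~\ref{series}.

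Now let $N\to\infty$ with $l$ fixed. Then \eqref{H2} holds. Any limit point of the sum of the $\kappa_{ij}$ over $j$ in block $q$ has the same L\'evy exponent as $\kappa^{pq}$, so it equals $\kappa^{pq}$. The types therefore converge to those of the averaged model. A diagonal choice of $N$ and $l$ ends the proof.
\end{proof}

\section{Proof of the main result: Theorem~\ref{main}}\label{sec:proof}

Part (i) is contained in Corollary~\ref{wellposed}.

For part (ii), take the subsequence and the pair $(\kappa,f^0)$ of Proposition~\ref{compactness}. For $g$ bounded and continuous on $\cC$, Proposition~\ref{independence} and Lemma~\ref{types} give
\[
\E\,\Big|\langle g,\mu_N\rangle-\int_0^1\langle g,f_\xi\rangle\,d\xi\Big|\to0.
\]
A countable convergence-determining family of such functions yields the weak convergence in probability. Part (iii) follows in the same way from Proposition~\ref{density}.\qed

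\begin{proof}[Proof of Corollary~\ref{iff}]
By Proposition~\ref{compactness}, the stated condition is equivalent to $n=0$. This proves one implication.

Suppose that $n\neq0$, and take $b=0$ and $K$ equal to a constant unit vector $e$. Under the limit law, $X_T-X_0=TVe+\sigma B_T$, where $V=L^\xi(1)$, with $\xi$ uniform, is independent of $B$. The limit therefore determines the law of $V$. A non-degenerate infinitely divisible law has unbounded support \cite[\S24]{Sa}, so $V$ is unbounded. In any representation with $n=0$, however, $V=m(\xi,[0,1])$ would be bounded.
\end{proof}

\section{The system without diffusion}\label{sec:nonoise}

We now assume \eqref{regular} and no longer normalize $\sigma$. We compare the deterministic system with a slightly noisy one, to which Theorem~\ref{main} applies. The constant $C$ is independent of $\sigma\in[0,1]$.

Set $v_{ij}=w_{ij}\I_{|w_{ij}|\leq R_0}$. By Lemma~\ref{series}, the row and column sums of $|\E v_{ij}|+\E v_{ij}^2$ are bounded. In particular, $v$ satisfies \eqref{H1}--\eqref{H2}.

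\subsection{Stability of the limiting equation}
Assume that the characteristics $\mu$ have jumps bounded by $R_0$. Then the Laplace exponent of $L_\mu$ is finite. Differentiating it twice gives, for $|\phi|\leq1$, $c\in\R$ and $k$ bounded,
\begin{equation}\label{esscher}
\E\,e^{cL_\mu(\phi)}\leq C_c,\qquad\E\big[e^{cL_\mu(\phi)}L_\mu(k)^2\big]\leq C_c\int k^2\,d|\mu|.
\end{equation}

\begin{lem}\label{limitstable}
If $n$ is supported in $\{|a|\leq R_0\}$, then \eqref{limit}--\eqref{LK} has a unique solution $f^\sigma$ for each $\sigma\in[0,1]$. Moreover, $d_{BL}(f_\xi^\sigma,f_\xi^{\tilde\sigma})\leq C|\sigma-\tilde\sigma|$.
\end{lem}

\begin{proof}
Take two families of laws $f_\zeta,\tilde f_\zeta$ and couplings $p_\zeta$ of them. Build $L$ from the characteristics $\kappa_\xi p$ on $\cC^2$. Solve the two equations, with noise intensities $\sigma$ and $\tilde\sigma$, using the same $L$, initial datum and Brownian motion.

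The first field is Lipschitz in $x$, and the time integral of its Lipschitz constant is at most
\[
U=\int_0^T\!\!\int\lambda_\gamma\,|L(\varphi_\gamma(y_s))|\,d\nu\,ds.
\]
The same holds for the second field, so both equations are well posed. Gronwall's lemma gives
\[
\sup_{s\leq t}|X_s-\tilde X_s|\leq Ce^U\Big(|\sigma-\tilde\sigma|\sup|B|+\int_0^t\!\!\int\big|L\big(\varphi_\gamma(y_s)-\varphi_\gamma(\tilde y_s)\big)\big|\,d\nu\,ds\Big).
\]
By Jensen's inequality, $e^{2U}$ is bounded by an average of terms $e^{cL(\phi)}+e^{-cL(\phi)}$ with $|\phi|\leq1$. Hence \eqref{esscher} yields
\[
\E\sup_{s\leq t}|X_s-\tilde X_s|^2\leq C|\sigma-\tilde\sigma|^2+C\int_0^t\operatorname*{ess\,sup}_\zeta\int\min(1,|y_s-\tilde y_s|^2)\,dp_\zeta\,ds.
\]
The law of $(X,\tilde X)$ is a coupling of the two Picard images, so this estimate can be iterated. After $k$ steps, the right-hand side is at most $C|\sigma-\tilde\sigma|^2+(CT)^k/k!$. Applied to consecutive Picard iterates, this gives existence. Applied to two solutions, it gives uniqueness and the stated bound.
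\end{proof}

\subsection{A substitute for the operator norm}
For $0<\delta\leq1$, set
\[
S(\delta)=\sup\Big\{\frac1N\sum_{i,j}\psi_iv_{ij}u_j:\ \psi,u\in[-1,1]^N,\ |\psi|_2\leq\delta,\ |u|_2\leq\delta\Big\}.
\]

\begin{lem}\label{bilinear}
For each fixed $\delta$, we have $S(\delta)\leq C\delta^2\log(e/\delta)$ with probability tending to one, where $C$ does not depend on $\delta$.
\end{lem}

\begin{proof}
By the Efron--Stein inequality, the variance of $S(\delta)$ is at most $C/N$. It is thus enough to bound its expectation.

The matrix $\E v$ contributes at most $C\delta^2$, by Schur's test. By symmetrization, we may replace $v-\E v$ by $(\epsilon_{ij}v_{ij})$, with independent fair signs, at the price of a factor $2$. Put $l=\log(e/\delta)$, and call an entry {\em small} if $|v_{ij}|\leq l^{-1/2}$. In the spirit of \cite{FO}, we first remove atypical vertices.

\step{Step 1: Atypical vertices.} Among the entries of row and column $i$, let $A_i$ be the sum of the squares of the small ones, and $A_i'$ the sum of the absolute values of the others. Independence gives $\E e^{lA_i}\leq e^{Cl}$ and $\E e^{A_i'}\leq e^{C\sqrt l}$. For $C_1$ large, the event that $i$ is {\em bad}, meaning $A_i>C_1$ or $A_i'>C_1l$, has probability at most $e^{-8l}$.

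Let $V$ be the sum of the squares of the entries with a bad index. By the Cauchy--Schwarz inequality, $\E V\leq CNe^{-4l}$. Given $v$, the contribution of these entries is at most the maximum of $4^N$ sub-Gaussian variables with variance $V/N^2$. Its expectation is therefore at most $C\,\E\sqrt{V/N}\leq C\delta^2$.

The remaining large entries contribute at most $C_1l\delta^2$, by Schur's test.

\step{Step 2: The remaining small entries.} Given $v$, we may replace their signs by standard Gaussian variables, up to a constant factor. Call $G$ the resulting matrix. Its variances have row and column sums at most $C_1$.

Let $\psi\in\{0,\pm1\}^N$ have $k$ non-zero entries. The Euclidean norm of $G^\top\psi$ has mean at most $\sqrt{C_1k}$, and it is a $\sqrt{C_1}$-Lipschitz function of the Gaussian variables. There are at most $(2eN/k)^k$ such vectors. Gaussian concentration and a union bound give a random $M_0$, with $\E M_0\leq C$, such that for all $k$ and all such $\psi$
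\[
|G^\top\psi|_2\leq M_0\sqrt{(k/N)\log(eN/k)}.
\]
Now take any admissible $\psi$ and write $\psi=\int_0^1\mathrm{sign}(\psi)\,\I_{|\psi|>t}\,dt$. The fraction $a(t)$ of entries with $|\psi_i|>t$ satisfies $\int_0^1t\,a(t)\,dt\leq\delta^2$. Since $a\log(e/a)\leq\min(1,4la+2\delta^2)$ on $[0,1]$, we get
\[
|G^\top\psi|_2\leq M_0\Big(C\delta+2\sqrt l\int_\delta^1\sqrt{a(t)}\,dt\Big)\leq CM_0\,\delta\,l.
\]
The last step is the Cauchy--Schwarz inequality with weight $t$. Multiplying by $|u|_2\leq\delta$ concludes the proof.
\end{proof}

\subsection{The local fields}
Let $X^\sigma$ solve \eqref{system} with the weights $v$ and $\sigma>0$, and set $H_i^\gamma(t)=\sum_jv_{ij}\,\varphi_\gamma(X_j^\sigma(t))$.

\begin{lem}\label{fields}
We have $\E|H_i^\gamma(t)|^2\leq C_\sigma$. Moreover, for all $\gamma$, $t$ and $r\geq0$,
\[
\limsup_{N\to\infty}\frac1N\sum_i\E\big[|H_i^\gamma(t)|\,\I_{|H_i^\gamma(t)|>r}\big]\leq Ce^{-r/2},
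\]
with $C$ independent of $\sigma$.
\end{lem}

\begin{proof}
Let $\Q$ be the law obtained by switching off column $i$. The density $d\PP/d\Q$ has second moment at most $\E\exp(C\sigma^{-2}\sum_jv_{ji}^2)\leq C_\sigma$. Under $\Q$, the paths with $j\neq i$ are independent of row $i$, and their laws form a tight family. For deterministic $|k_j|\leq2$, we have
\[
\E\Big|\sum_jv_{ij}k_j\Big|^4\leq C\sum_j\big(|\E v_{ij}|+\E v_{ij}^2\big)|k_j|.
\]
The Cauchy--Schwarz inequality then gives the first bound. It also shows that $t\mapsto H_i^\gamma(t)$ is continuous in $L^2(\PP)$, uniformly in $i$ and $N$.

Next, add to each agent a coordinate that starts from $0$ and has the interaction kernel $A\varphi_\gamma(y)$, where $A>0$. This does not change $X^\sigma$. The increment of the new coordinate over $[t,t+h]$, divided by $Ah$, equals $h^{-1}\int_t^{t+h}H_i^\gamma\,ds$ up to a Gaussian error of variance $\sigma^2/(A^2h)$.

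In the independent system \eqref{fixed}, the same quantity has the form $L_\mu(\phi)$ with $|\phi|\leq1$, up to the same error. Apply Proposition~\ref{independence} on $[0,T+1]$ together with \eqref{esscher}. Then let $A\to\infty$ and finally $h\to0$. We obtain
\[
\limsup_{N\to\infty}\frac1N\sum_i\E\min\big(e^{|H_i^\gamma(t)|},e^k\big)\leq C\quad\mbox{for all }k.
\]
The range $r<|H_i^\gamma|\leq k$ thus contributes at most $Ce^{-r/2}$. The range $|H_i^\gamma|>k$ contributes at most $C_\sigma/k$, and we let $k\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{nonoise}}
Take the subsequence and the pair $(\kappa,f^0)$ that Theorem~\ref{main} gives for the weights $v$. They do not depend on $\sigma$. By Theorem~\ref{main} and Lemma~\ref{limitstable}, it only remains to compare the deterministic solution $X$ with $X^\sigma$, for the same initial data.

Let $I$ be the set of rows where $w$ and $v$ differ. By assumption, $|I|/N\to0$ in probability. Set
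\[
Y_i=X_i-X_i^\sigma+\sigma B_i,\qquad\chi(y)=\frac{|y|^2}{1+|y|^2},\qquad D(t)=\sigma^2+\frac1N\sum_{i\notin I}\chi(Y_i(t)).
\]
The paths $Y_i$ are $C^1$, and we have $|\nabla\chi|\leq1$, $|\nabla\chi|^2\leq4\chi$ and $|y||\nabla\chi(y)|\leq2\chi(y)$.

For fixed $\sigma$, the following hold with probability tending to one: $|I|\leq\sigma^2N$; $\frac1N\sum_i\sup|B_i|^2\leq C$; and the bound of Lemma~\ref{bilinear} holds for all $\delta\in[\sigma,1]$. For the last point, finitely many dyadic values of $\delta$ suffice. On this event, the vector $e_i=\min(1,|X_i-X_i^\sigma|)$ satisfies $|e|_2^2\leq CD$.

The drift $b$ contributes at most $CD$ to $D'$. The interaction contributes the $\nu$-integral of
\[
\begin{split}
&\frac1N\sum_{i\notin I}\sum_j\nabla\chi(Y_i)\cdot\alpha_\gamma(X_i)\,v_{ij}\,\big(\varphi_\gamma(X_j)-\varphi_\gamma(X_j^\sigma)\big)\\
&\qquad+\frac1N\sum_{i\notin I}\nabla\chi(Y_i)\cdot\big(\alpha_\gamma(X_i)-\alpha_\gamma(X_i^\sigma)\big)\,H_i^\gamma.
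\end{split}
\]
The differences of $\varphi_\gamma$ and $\alpha_\gamma$ are bounded by $2\lambda_\gamma e_j$ and $2\lambda_\gamma e_i$. Put $u=\log(e+1/D)$. By Lemma~\ref{bilinear}, the first sum is at most $C\lambda_\gamma Du$. For any $r$, the second is at most
\[
C\lambda_\gamma\big(rD+A_r^\gamma\big),\qquad A_r^\gamma=\frac1N\sum_i|H_i^\gamma|\,\I_{|H_i^\gamma|>r}.
\]
Choose $r=\lceil4u\rceil$. Then $e^{-r/4}\leq D$, and $r\leq r_\sigma:=\lceil4\log(e+\sigma^{-2})\rceil$. Hence
\[
D'\leq CD\,(u+V),\qquad V(t)=\sum_{r\leq r_\sigma}e^{r/4}\int\lambda_\gamma A_r^\gamma(t)\,\nu(d\gamma).
\]
By Lemma~\ref{fields} and Fatou's lemma, $\limsup_N\E\int_0^TV\,dt\leq C$, uniformly in $\sigma$.

The differential inequality implies $u'\geq-C(u+V)$, and $D(0)=\sigma^2$. Therefore
\[
\inf_{t\leq T}u(t)\geq e^{-CT}\log\sigma^{-2}-C\int_0^TV\,dt.
\]
It follows that $\sup_tD(t)$, and with it $\sup_t|e(t)|_2$, tends to zero in probability when $N\to\infty$ and then $\sigma\to0$. This concludes the proof of Theorem~\ref{nonoise}.\qed

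\appendix
\section{Technical proof from Section 2}

\begin{proof}[Proof of Lemma~\ref{series}]
The convergence $\max q_{ij}\to0$ follows from \eqref{H2}. Let $(w_j)$ be any row or column.

Take the $u_j$ independent and uniform in $[-1,1]$, and let $\eps<1/2$. By \eqref{H1}, there is $t_\eps\in(0,1]$, independent of the row or column, such that
\[
\prod_j\E\,\frac{\sin(t_\eps w_j)}{t_\eps w_j}=\E\cos\Big(t_\eps\sum_ju_jw_j\Big)\geq1-\eps.
\]
Every factor lies in $[-1/4,1]$, so all of them are positive. Taking logarithms and using $1-\frac{\sin x}{x}\geq\frac17\min(1,x^2)$ gives
\[
\sum_j\E\min(1,t_\eps^2w_j^2)\leq14\eps.
\]
Hence $\sum_j\PP(|w_j|>1/t_\eps)\leq14\eps$, and $\sum_j\E\tau(w_j)^2\leq C$.

Finally, take $u_j=\mathrm{sign}(m_j)$, where $m_j=\E\tau(w_j)$. Then
\[
\sum_j|m_j|=\sum_ju_jw_j-\sum_ju_j(\tau(w_j)-m_j)-\sum_ju_j(w_j-\tau(w_j)).
\]
The first sum on the right is bounded in probability by \eqref{H1}, and the two others by the estimates just proved. The deterministic left-hand side is therefore bounded.
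\end{proof}

\end{document}
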